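\documentclass[12pt]{amsart}
\usepackage[a4paper,hmargin=2cm,vmargin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\adj}{adj}
\newcommand{\Num}{\mathcal N}
\newcommand{\Crt}{\mathcal C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\xs}{x_*}
\newcommand{\an}{\mathsf a}
\newcommand{\bn}{\mathsf b}
\newcommand{\cn}{\mathfrak c_n}
\newcommand{\semi}{\mu_{\mathrm{sc}}}

\begin{document}

\title[Limit law for the number of local maxima and saddles]{Limit law for the number of local maxima and saddles of mixed $p$-spin Hamiltonians}
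\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an arbitrary spherical mixed $p$-spin model without external field we find the limit law of the number of local maxima of given radial derivative, divided by its mean. The limit is $1$ if the mixture has no $2$-spin term, and an explicit non-degenerate log-normal variable otherwise. This proves, in a strong form, the conjecture of Belius and Schmidt that the quenched and annealed complexities agree.

The result also holds for the total number of local maxima, for the number of saddles of any index, and for the number of critical points of given radial derivative. For pure models it gives concentration at all energies below the ground state for every $p\ge3$, which was known for $p\ge32$. The main tool is a bound, sharp up to constants, on the Wiener chaos expansion of the absolute determinant of a shifted GOE matrix with prescribed index.
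\end{abstract}

\maketitle

\section{Introduction}

On average, the Hamiltonian of a spherical mixed $p$-spin model has exponentially many critical points of every index \cite{ABC13,AB13}. An average of this size may be carried by rare realizations, so it need not describe a typical landscape. Belius and Schmidt \cite{BS22} discovered that for local maxima with prescribed radial derivative the second moment equals the squared mean up to a factor $e^{o(N)}$, whatever the mixture. They conjectured that the quenched and annealed complexities agree. We prove this by determining the limit law of the count divided by its mean. The result includes the marginal local maxima, which dominate the total number, and extends to saddles.

Let $\xi(t)=\sum_{p\ge2}a_pt^p$, with $a_p\ge0$, have radius of convergence greater than $1$ and not be of the form $ct^2$. Let $H_N$ be the centered Gaussian field with
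$$\Cov[H_N(\sigma),H_N(\tau)]=N\xi(\sigma\cdot\tau),$$
which is smooth near the unit sphere $S_{N-1}\subset\R^N$. Critical points are taken with respect to the sphere. The index is the number of positive eigenvalues of the spherical Hessian, so local maxima have index $0$. We write $\Num(D)$ and $\Crt(D)$ for the number of local maxima and of critical points with $\frac1N\partial_rH_N\in D$, and $\Crt_k$ for the number of critical points of index $k$.

After multiplying $H_N$ by a constant we may assume $\xi''(1)=1$. Set
$$\kappa=\frac1{\xi'(1)}>1,\qquad v=1+\frac1\kappa,\qquad \theta=\xi''(0)=2a_2,\qquad \rho=\kappa\theta<1 .$$
With $\semi$ the semicircle law on $[-2,2]$, the annealed complexity of critical points of radial derivative $x$ is
$$\Sigma(x)=\frac{1+\ln\kappa}2-\frac{x^2}{2v}+\Phi(x),\qquad \Phi(x)=\int\ln|x-\lambda|\,\semi(d\lambda).$$
Here $\Phi(x)=\frac{x^2}4-\frac12$ for $|x|\le2$ and $\Phi'(x)=\frac12(x-\sqrt{x^2-4})$ for $x\ge2$. The function $\Sigma$ is even and strictly decreasing on $[0,\infty)$, where it has a zero $r_0>2$. In the notation of \cite{BS22} one has $r_\infty=2$ and $I=\Sigma$ on $[2,\infty)$.

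Let $\ell_N\to\ell\in[-\infty,\infty)$, with $\ell_N=2+O(N^{-2/3})$ if $\ell=2$. We consider three counts $Z_N$ and attach two numbers $\xs,\mu$ to each. The first is the radial derivative of a typical counted point.
\begin{enumerate}[(a)]
\item $Z_N=\Num([\ell_N,\infty))$. If $\ell<2$ then $\xs=2$, $\mu=2/v$. If $\ell\ge2$ then $\xs=\ell$, $\mu=\Phi'(\ell)$.
\item $Z_N=\Crt([\ell_N,\infty))$. Here $\xs=\max(\ell,0)$ and $\mu=\Phi'(\xs)$.
\item $Z_N=\Crt_{k_N}$, where $0\le k_N\le N-1$ and $k_N/N\to\semi([\xs,2])$ with $\xs\in[-2,2]$. Here $\mu=\xs/v$.
\end{enumerate}
The choice $\ell_N=-\infty$ is allowed and gives the total numbers. Define
$$p_0=2,\quad p_1=\frac{2\sqrt\theta\,\xs}{v},\quad p_{k+1}=p_1p_k-\rho p_{k-1};\qquad q_0=1,\quad q_1=\mu,\quad q_{k+1}=\xs q_k-q_{k-1},$$
and
\begin{equation}\label{eq:var}
\delta_k=p_k-2\theta^{k/2}q_k,\qquad \varsigma^2=\sum_{k\ge1}\frac{\delta_k^2}{2k}.
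\end{equation}

\begin{theorem}[Limit law]\label{thm:main}
Let $Z_N$ be as in (a), (b) or (c), and assume that $\E Z_N\to\infty$, which is automatic if $\xs<r_0$. Then $\varsigma<\infty$,
$$\frac{\E[Z_N^2]}{\E[Z_N]^2}\to e^{\varsigma^2},\qquad\text{and}\qquad \frac{Z_N}{\E Z_N}\to e^{\varsigma G-\varsigma^2/2}\quad\text{in distribution},$$
where $G$ is standard Gaussian. Moreover $\varsigma=0$ if and only if $a_2=0$, and in that case $Z_N/\E Z_N\to1$ in $L^2$. In (a) and (b) one may replace $[\ell_N,\infty)$ by $[\ell_N,\ell']$ for any constant $\ell'>\xs$.
\end{theorem}

In particular $\ln Z_N-\ln\E Z_N$ is tight. Conjecture 1.2 of \cite{BS22} only requires it to be $o(N)$.

\begin{corollary}[Quenched equals annealed]\label{cor:conj}
For every $x\in[r_\infty,r_0]$,
$$\lim_{\varepsilon\searrow0}\lim_{N\to\infty}\frac1N\ln\Num([x-\varepsilon,x+\varepsilon])=I(x)\quad\text{in probability}.$$
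\end{corollary}

It was suggested in \cite{BS22} that for $a_2=0$ the second moment should be asymptotic to the squared mean. Theorem \ref{thm:main} confirms this and shows that it fails whenever $a_2>0$. For the total number of critical points, for instance, $\delta_{2j}=2(-1)^j(\rho^j-\theta^j)$ and the odd terms vanish, so that
$$\frac{\E[\Crt(\R)^2]}{\E[\Crt(\R)]^2}\to1+\frac{(\rho-\theta)^2}{(1-\rho^2)(1-\theta^2)}.$$

For the pure model $\xi(t)=t^p$ one has $\partial_rH_N=pH_N$, so (b) is a count by energy. Let $E_\infty<E_0$ be the energies that correspond to $r_\infty$ and $r_0$.

\begin{corollary}[Pure models]\label{cor:pure}
For every $p\ge3$ and $E<E_0$, the number of critical points of the pure $p$-spin Hamiltonian with $H_N\ge NE$, divided by its mean, converges to $1$ in $L^2$. The same holds for the number of critical points of index $k_N$, for any sequence $0\le k_N\le N-1$.
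\end{corollary}

Subag \cite{Sub17} proved the first statement for $E\in(E_\infty,E_0)$. Subag and Zeitouni \cite{SZ21} proved it for $E<E_\infty$ when $p\ge32$, and expected it to hold for all $p\ge3$.

The proof has three steps. First, the inequality at the heart of \cite{BS22} lets us discard pairs of critical points that are not almost orthogonal. For the remaining pairs the two Hessians are still correlated, with correlation close to $\theta$. In the bulk and at the edge of the spectrum their determinants do not concentrate, and the index constraint may be a rare event, so H\"older's inequality loses too much. The second step, Theorem \ref{thm:chaos}, avoids this loss by means of a differential equation that $|\det|$ satisfies regardless of the index constraint. It follows that $Z_N$ is asymptotically a function of the $2$-spin couplings alone. In the third step we identify that function.

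The use of the Kac-Rice formula for such landscapes goes back to \cite{Fyo04,ABC13}, and our two point formula follows \cite{Sub17,BSZ20}. For mixed models at fixed energy, second moment results on exponential scale were obtained near the ground state for almost pure models in \cite{BSZ20}, and at the ground state for 1RSB models in \cite{HS23}; see the survey \cite{Sub26}. At fixed energy the quenched and annealed complexities can differ \cite{AB13,KD23}. We treat neither that problem nor external fields. Chaos expansions of critical point counts in fixed dimension appear for example in \cite{Nic15}, which also studies the second chaos of $|\det|$. Our third step is modelled on small subgraph conditioning \cite{RW94,Jan95} and on the log-normal limit in \cite{ALR87}, and it uses loop equations as in \cite{Joh98}.

Section \ref{sec:moments} contains the one and two point estimates and Section \ref{sec:chaos} the chaos bound. Section \ref{sec:reduction} reduces the count to the $2$-spin couplings. Section \ref{sec:main} proves Theorem \ref{thm:main} and its corollaries.

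\section{One and two point estimates}\label{sec:moments}

We fix notation, state three lemmata, and then prove them. Constants $c,C>0$ do not depend on $N$, which is assumed large.

Put $n=N-1$ and $h=H_N/\sqrt{Nn}$. For $m\in\{n,n-1,n-2\}$, and occasionally $m=n+1$, let $A_m$ be an $m\times m$ GOE matrix with variance $1/n$ off the diagonal and $2/n$ on it. For functions of a symmetric matrix, $\nabla$ is the gradient for the inner product $\tr(YY')$. Thus $\E[A_{ij}\psi(A)]=\frac2n\E[\nabla_{ij}\psi(A)]$ for $A=A_m$. Let $\ind Y$ be the number of negative eigenvalues of $Y$, and for $K\subset\mathbb Z$ set
$$f_K(Y)=|\det Y|\,\one_{\{\ind Y\in K\}}.$$
The index changes only where the determinant vanishes. Hence $f_K$ is locally Lipschitz and
\begin{equation}\label{eq:pde}
Y\,\nabla f_K(Y)=f_K(Y)\,\mathrm{Id}\quad\text{almost everywhere}.
\end{equation}

At a fixed point of the sphere, $X=\partial_rh$, the spherical gradient, and the restriction $A$ of the Euclidean Hessian to the tangent space are independent. Their laws are $N(0,v/n)$, $N(0,\mathrm{Id}/\kappa n)$ and that of $A_n$. The spherical Hessian is $A-X$. We denote the density of $X$ by $\varphi$.

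The variable $Z=Z_N$ counts critical points with $X\in D$ and index in $K$. In case (a), $D=[\sqrt{N/n}\,\ell_N,\infty)$ and $K=\{0\}$. In case (b), $D$ is the same and $K=\mathbb Z$. In case (c), $D=\R$ and $K=\{k_N\}$. We write $Z(B)$ for the count with $D$ replaced by $B$. Let
$$K_n=K,\qquad K_{m-1}=K_m\cup(K_m-1),\qquad u_m(x)=\E f_{K_m}(x-A_m).$$
The Kac-Rice formula \cite[Chapter 6]{AW09} gives
\begin{equation}\label{eq:KR1}
\E Z=\cn M,\qquad M=\int_D\varphi u_n\,dx,\qquad \cn=|S_n|\Big(\frac{\kappa n}{2\pi}\Big)^{n/2}=(e\kappa)^{n/2+o(n)}.
\end{equation}

The sets $K_m$ arise as follows. Let $Y=\left(\begin{smallmatrix}Y'&z\\ z^T&y\end{smallmatrix}\right)$ with $z=\sqrt b\,e$ and $|e|=1$. Put $\gamma=e^TY'^{-1}e$. By the Schur complement formula $f_K(Y)$ equals
\begin{equation}\label{eq:schur}
F(Y',e,y,b):=|\det Y'|\Big((y-b\gamma)_+\one_{\{\ind Y'\in K\}}+(y-b\gamma)_-\one_{\{\ind Y'+1\in K\}}\Big).
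\end{equation}
If $Y''$ is the compression of $Y'$ to $e^\perp$, then $\gamma\det Y'=\det Y''$ and $\ind Y'-\ind Y''\in\{0,1\}$. Therefore $F$ is convex in $y$, vanishes at $y=b=0$, and satisfies
\begin{equation}\label{eq:lip}
|F(Y',e,y,b)-F(Y',e,\tilde y,\tilde b)|\le(|y-\tilde y|+|b-\tilde b|)\,\bar F,\qquad \bar F:=f_{K_{n-1}}(Y')+f_{K_{n-2}}(Y'').
\end{equation}

\begin{lemma}[First moment]\label{lem:one}
In each of the cases (a), (b), (c):
\begin{enumerate}[(i)]
\item $\frac1n\ln M\to\Phi(\xs)-\xs^2/2v$, that is, $\frac1n\ln\E Z\to\Sigma(\xs)$.
\item There are $L,\eta>0$ such that for $m\in\{n,n-1,n-2\}$,
$$\int_{|x-\xs|\le\eta}e^{-Ln\,\mathrm{dist}(x,D)}\varphi(x)u_m(x)\,dx\le CM.$$
\item $M^{-1}\int_D\varphi(x)u_n(x+y/n)\,dx\to e^{\mu y}$ for every $y\in\R$.
\end{enumerate}
\end{lemma}

By (i), the assumption $\E Z\to\infty$ implies $|\xs|\le r_0$.

Next let $h_1,h_2$ be jointly Gaussian copies of $h$ with cross covariance $\zeta(\sigma\cdot\tau)/n$. We need two choices. For $\zeta=\xi$ the copies are equal. For $\zeta(t)=\theta t^2/2$ they share the $2$-spin part and are otherwise independent. Let $Z_2^\zeta(B,\mathcal A)$ be the number of pairs $(\sigma_1,\sigma_2)$ with $\sigma_1\cdot\sigma_2\in\mathcal A$ such that $\sigma_i$ is counted by $Z(B)$ for $h_i$. With derivatives of $\zeta$ evaluated at $\alpha$, put
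$$g(\alpha)=\frac{1-\kappa^2\zeta'^2}{1-\alpha^2},\qquad \chi(\alpha)=(1-\alpha^2)\zeta''-\alpha\zeta',$$
$$v_\pm(\alpha)=v\pm\alpha(\zeta'+\alpha\zeta'')-\frac{(1-\alpha^2)(\zeta'+\alpha\zeta'')^2}{\kappa^{-1}\pm\chi}.$$

\begin{lemma}[Two point formula]\label{lem:two}
For Borel sets $B\subset\R$ and $\mathcal A\subset(-1,1)$,
\begin{equation}\label{eq:KR2}
\E Z_2^\zeta(B,\mathcal A)=\cn^2\frac{|S_{n-1}|}{|S_n|}\int_{\mathcal A}\frac{g(\alpha)^{-(n-1)/2}}{\sqrt{(1-\alpha^2)(1-\kappa^2\chi^2)}}\,\E_\alpha\Big[\prod_{i=1}^2\one_B(X_i)F(X_i-A^{(i)},e_i,y_i,b_i)\Big]d\alpha .
\end{equation}
Under $\P_\alpha$ the matrices $A^{(1)},A^{(2)}$ are jointly Gaussian copies of $A_{n-1}$ with correlation $\zeta''(\alpha)$, independent of $(X_i,e_i,y_i,b_i)_{i=1,2}$. The vector $\sqrt n(X_1,X_2)$ is centered Gaussian, and its covariance has eigenvalues $v_\pm(\alpha)$ with eigenvectors $(1,\pm1)$. Furthermore:
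\begin{enumerate}[(i)]
\item If $\zeta=\xi$ and $\alpha\ge-\frac12$, then $1-\kappa^2\chi^2\ge c(1-\alpha)$ and $\||y_i|+b_i\|_p\le C_p\sqrt{1-\alpha}$ for all $p<\infty$.
\item Condition on $(X_1,X_2)=(x_1,x_2)$. For small $|\alpha|$ and bounded $x_1,x_2$, the variables $y_i,b_i$ are bounded in $L^2$. As $n\to\infty$, $\alpha\to0$ and $x_1,x_2\to\xs$, they converge in $L^2$ to $y_*=(1-2\theta/v)\xs$ and $b_*=1-\theta\rho$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Negligible contributions]\label{lem:negl}
Assume $\E Z\to\infty$. For fixed $\varepsilon>0$ and $\alpha_1\in(0,1)$, and any $\varepsilon_n\to0$,
$$\E\big[Z(D\setminus[\xs-\varepsilon,\xs+\varepsilon])^2\big]+\E Z_2^\xi\big([\xs-\varepsilon_n,\xs+\varepsilon_n],[\alpha_1,1)\big)\le e^{-cn}\,\E[Z]^2 .$$
\end{lemma}

The proofs use three standard facts about the GOE.

\smallskip\noindent(G1) The $L^4$ norms of $\det(x-A_m)$ and $\|\adj(x-A_m)\|_{\mathrm{op}}$ are at most $e^{n\Phi(x)+o(n)}$, locally uniformly in $x$. They are also at most $C(3+|x|)^n$ for all $x$. Indeed, for $\eta\le1$ both variables are bounded by $\eta^{-1}\prod_i\max(|x-\lambda_i|,\eta)$. The logarithm of this is a $C/\eta$-Lipschitz function of independent standard Gaussians, so Gaussian concentration and Wigner's theorem apply.

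\smallskip\noindent(G2) One has $\P(\|A_m\|_{\mathrm{op}}>2+\varepsilon)\le e^{-cn}$. The empirical spectral distribution is at Kolmogorov distance more than $\varepsilon$ from $\semi$ with probability at most $e^{-cn^2}$ \cite[Section 2.6]{AGZ10}.

\smallskip\noindent(G3) Let $\varrho_{m,k}$ be the density of the $(k+1)$-th largest eigenvalue $\lambda_{k+1}$ of $A_{m+1}$. The joint density of the eigenvalues gives, as in \cite[Lemma 3.3]{ABC13},
$$\E f_{\{k\}}(x-A_m)=C_{m,n}\,e^{nx^2/4}\varrho_{m,k}(x),\qquad C_{m,n}=\sqrt2\,(2/n)^{\frac{m+1}2}\Gamma\big(\tfrac{m+1}2\big).$$
Here $C_{m,n}\sim C_{n,n}=e^{-n/2+o(n)}$. Note that $\varphi(x)e^{nx^2/4}$ is proportional to $e^{-n\omega x^2}$, where $\omega=\frac{\kappa-1}{4(\kappa+1)}$.

\begin{proof}[\bf Proof of Lemma \ref{lem:one}]
Fix $\varepsilon>0$. By (G1), (G2) and inspection of the three cases, every $x$ within distance $o(1)$ of $D$ with $|x-\xs|\ge\varepsilon$ satisfies
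\begin{equation}\label{eq:dich}
|x|\ge|\xs|+\varepsilon\qquad\text{or}\qquad\max_m\|f_{K_m}(x-A_m)\|_2\le e^{-cn^2}.
\end{equation}
Since $\Sigma$ is strictly decreasing in $|x|$, such $x$ contribute at most $\exp(n(\Phi(\xs)-\xs^2/2v-c))$ to $M$ and to the integral in (iii). Together with (G1) this gives the upper bound in (i). We distinguish two situations.

\smallskip\noindent\emph{Case (b), and case (a) with $\ell\ge2$.} Let $\mathcal J$ be a small fixed interval around $\xs$ if $\xs\ne2$, and $\mathcal J=\{x:|x-\inf D|\le n^{-2/3}\}$ if $\xs=2$. We claim that uniformly for $x\in\mathcal J$ and bounded $y$,
\begin{equation}\label{eq:local}
u_n(x)=e^{n\Phi(x)+o(n)},\qquad u_m(x)\le Cu_n(x),\qquad u_n(x+y/n)=(1+o(1))e^{\Phi'(x)y}u_n(x).
\end{equation}
For $\xs<2$ this follows from (G3), because the mean GOE density converges to the semicircle density locally uniformly in the bulk.

For $\xs=2$ it follows from (G3), because $n^{-2/3}\sum_{k\in K_m}\varrho_{m,k}(2+yn^{-2/3})$ converges locally uniformly to a positive continuous function. In case (b) this and the bulk statement are classical \cite{FFG06}, \cite[Section 3.9]{AGZ10}. In case (a), $\varrho_{m,0}$ is log-concave by Pr\'ekopa's theorem, so its weak convergence to the Tracy--Widom law \cite{TW96} is locally uniform.

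For $\xs>2$ consider $\pi_m(x)=\E\det(x-A_m)$. These are monic Hermite polynomials. Their zeros lie in $[-2,2]$, interlace, and are asymptotically distributed as $\semi$. Hence they satisfy \eqref{eq:local}, and $u_m=(1+o(1))\pi_m$ on $\mathcal J$ by (G1) and (G2).

Now (i) follows from \eqref{eq:local}. Iterating its last relation gives $\varphi u_m(x)\le Ce^{Cn|x-x'|}\varphi u_n(x')$ for $x,x'\in\mathcal J$. Taking $x'\in D$ within $1/n$ of $\inf D$ when $x\notin D$, we see that $\mathcal J$ contributes at most $CM$ to the integral in (ii), for $L$ large. If $\xs=2$, the rest of $[2-\eta,2+\eta]$ contributes at most $n^Ce^{-cn^{1/3}}M$ to the integrals in (ii) and (iii), by (G3) and $\sum_k\int\varrho_{m,k}=m+1$. This proves (ii), and (iii) follows from \eqref{eq:local}.

\smallskip\noindent\emph{Case (c), and case (a) with $\ell<2$.} Here \eqref{eq:dich} holds without reference to $D$, and $D$ contains a neighbourhood of $\xs$, so we may take $D=\R$. Put $M_m(k)=\int\varphi(x)\E f_{\{k\}}(x-A_m)dx$, which vanishes unless $0\le k\le m$. Consider any such $k$ with $k/n\to\semi([\xs,2])$. By (G3),
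\begin{equation}\label{eq:Mmk}
M_m(k)=C_{m,n}\sqrt{n/2\pi v}\;\E\exp(-n\omega\lambda_{k+1}^2),
\end{equation}
and $\lambda_{k+1}\to\xs$ in probability. So (i) holds for each $M_m(k)$. Claim (iii) follows by shifting the variable of integration, since $\varphi(x-y/n)/\varphi(x)\to e^{xy/v}$. For (ii) it suffices to show, for $m\in\{n,n-1\}$, that
\begin{equation}\label{eq:compare}
M_{m-1}(k)\le CM_m(k)\qquad\text{and}\qquad M_{m-1}(k-1)\le CM_m(k).
\end{equation}
The symmetry $M_m(k)=M_m(m-k)$ exchanges these inequalities and reverses the sign of $\xs$. If $\xs>0$, then $\lambda_k\ge\lambda_{k+1}\ge0$ outside an event of probability $e^{-cn^2}$, so \eqref{eq:Mmk} gives $M_{m-1}(k-1)\le2M_{m-1}(k)$. It is therefore enough to prove the first inequality for $\xs\ge0$.

The function $w(S)=\E f_{\{k\}}(S-A_m)$ is smooth and conjugation invariant. By \eqref{eq:pde} and Gaussian integration by parts, $S\nabla w+\frac2n\nabla\nabla w=w\,\mathrm{Id}$, where $\nabla\nabla$ is a matrix product. At $S=\mathrm{diag}(s_1,\dots,s_m)$, second order perturbation of the eigenvalues turns the $(1,1)$ entry into
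$$s_1\partial_1w+\frac2n\partial_1^2w+\frac1n\sum_{l\ne1}\frac{\partial_1w-\partial_lw}{s_1-s_l}=w .$$
Write $w(x,t)$ for the value at $\mathrm{diag}(x+t,x,\dots,x)$. It is convex in $t$ by \eqref{eq:schur}. So for $t>0$,
$$\Big(t^2+xt+\frac mn\Big)\partial_tw=tw+\frac1n\partial_xw-\frac{2t}n\partial_t^2w\le tw+\frac1n\partial_xw .$$
For $x\in[-1,3]$ the bracket is comparable to $1+t^2$. Divide by it, multiply by $\varphi(x)$, and integrate over $[-1,3]$, by parts in the last term. The boundary term at $-1$ is negative. At $3$ we have $\varphi(3)w(3,t)\le(1+t)M_m(k)$, by (G1), (i) and $\Sigma(3)<\Sigma(\xs)$. Thus $W(t)=\int_{-1}^3\varphi(x)w(x,t)dx$ satisfies
$$W'(t)\le\frac{(t+C)W(t)+C(1+t)M_m(k)}{1+t^2},\qquad W(0)\le M_m(k).$$
Gr\"onwall's lemma applied to $W(t)/\sqrt{1+t^2}$ bounds this ratio by $CM_m(k)$. By \eqref{eq:schur} its limit as $t\to\infty$ is $\int_{-1}^3\varphi(x)\E f_{\{k\}}(x-A_{m-1})dx$. This equals $(1-o(1))M_{m-1}(k)$ by \eqref{eq:dich}, which proves \eqref{eq:compare}.
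\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{lem:two}]
Let $\sigma_1\cdot\sigma_2=\alpha=\cos\vartheta$ and $s=\sin\vartheta$. Let $\tau_i$ be the unit tangent vector at $\sigma_i$ that points to the other point, and $E=\{\sigma_1,\sigma_2\}^\perp$. Differentiating the covariance shows that the derivatives of $h_i$ at $\sigma_i$ fall into three independent groups. We list the cross covariances that we need, multiplied by $n$.

The first group consists of the restrictions $A^{(i)}$ of the Euclidean Hessians to $E$. They have the stated law.

The second consists of the vectors $G_i=\nabla h_i|_E$ and $z_i=-\partial_{\tau_i}\nabla h_i|_E$. Different coordinates are independent and identically distributed. In one coordinate, $(G_1,G_2)$ has covariance $\zeta'$ and $(z_1,G_2)$ has covariance $-s\zeta''$.

The third consists of the scalars $X_i$, $d_i=\partial_{\tau_i}h_i$ and $y_i=X_i-\partial_{\tau_i}^2h_i$. The covariances of $(d_1,d_2)$, $(X_1,d_2)$ and $(X_1,X_2)$ are $\chi$, $s(\zeta'+\alpha\zeta'')$ and $\alpha(\zeta'+\alpha\zeta'')$. At $\alpha=0$ the covariance of $(\partial_{\tau_1}^2h_1,X_2)$ is $2\theta$.

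The pair of gradients is non-degenerate. Indeed $\kappa|\zeta'|\le|\alpha|$, and $\kappa|\chi|\le\rho$ for the second choice of $\zeta$. For $\zeta=\xi$ write $\xi(\cos\vartheta)=\sum_l\beta_l\cos l\vartheta$ with $\beta_l\ge0$. Then $\kappa^{-1}\pm\chi=\sum_l\beta_ll^2(1\mp\cos l\vartheta)$. Since $\beta_p,\beta_{p-2}>0$ for some $p\ge3$, both sums are positive on $(0,\pi)$, and the first bound in (i) holds.

The density of the two gradients at zero is $(\kappa n/2\pi)^n(1-\kappa^2\zeta'^2)^{-(n-1)/2}(1-\kappa^2\chi^2)^{-1/2}$. The overlap has volume element $|S_n||S_{n-1}|s^{n-2}d\alpha$. So \eqref{eq:KR2} is the Kac-Rice formula, with $\P_\alpha$ the law given $G_i=0$ and $d_i=0$ for $i=1,2$, and with $z_i=\sqrt{b_i}\,e_i$. Gaussian regression gives $v_\pm$ and (ii).

Finally let $\zeta=\xi$. Up to sign, $y_1$ and each coordinate of $z_1$ is the derivative at $\sigma_1$ of a component of the gradient along the great circle through $\sigma_1,\sigma_2$. It differs from the corresponding difference quotient by $O(\vartheta/\sqrt n)$ in $L^2$, and that quotient is conditioned to vanish. Its conditional variance is therefore $O((1-\alpha)/n)$. This completes (i).
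\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{lem:negl}]
Take $\zeta=\xi$ and $\bar x^2=\frac{\ln\kappa}{2\omega}=2\frac{\kappa+1}{\kappa-1}\ln\kappa$. We use the following inequalities of Belius and Schmidt, valid for $\alpha\in[0,1)$:
\begin{equation}\label{eq:BS}
0\le\bar x^2\Big(\frac1v-\frac1{v_+(\alpha)}\Big)\le\frac12\ln g(\alpha)\le\frac12\ln\kappa .
\end{equation}
In their notation $Q=1-2/v_+$. The outer inequalities are (3.2) and Lemma 3.4 of \cite{BS22}. The middle one says that the right side of their (3.3) is non-negative, which is what the proof of their Theorem 3.1 establishes.

Consider the two point complexity
$$S(x,\alpha)=2\Sigma(x)+x^2\Big(\frac1v-\frac1{v_+(\alpha)}\Big)-\frac12\ln g(\alpha)\le2\Sigma(x)-\frac12\Big(1-\frac{x^2}{\bar x^2}\Big)\ln g(\alpha).$$
We have $\Sigma(x)\le\frac12\ln\kappa-\omega x^2=\frac12(1-x^2/\bar x^2)\ln\kappa$, strictly for $|x|>2$. Hence $r_0<\bar x$. Also $g>1$ on $(0,1)$ and $g(1-)=\kappa$. Treating $|x|\le\bar x$ and $|x|\ge\bar x$ separately, we get
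\begin{equation}\label{eq:S}
\sup_{\alpha\in[0,1)}S(x,\alpha)\le\max(2\Sigma(x),\Sigma(x))\ \text{ for all }x,\qquad\sup_{\alpha\in[\alpha_1,1)}S(\xs,\alpha)<2\Sigma(\xs).
\end{equation}

Let $\Psi(x)$ be the $L^2$ norm of $\bar F$ for $Y'=x-A_{n-1}$. By \eqref{eq:lip}, Cauchy--Schwarz in the matrices, H\"older's inequality and Lemma \ref{lem:two}(i), the expectation in \eqref{eq:KR2} is at most
$$C_q(1-\alpha)\,\Big\|\prod_i\one_B(X_i)\Psi(X_i)\Big\|_q\qquad\text{for any }q>1,\ \alpha\ge-\tfrac12.$$
The factor $1-\alpha$ cancels the singularity in \eqref{eq:KR2}. If $B$ is an interval, then $\P_\alpha(X_1,X_2\in B)\le\exp(-n\inf_Bx^2/v_+)$, as one sees by considering $(X_1+X_2)/2$. Use (G1) and let $q\searrow1$. For an interval $B\subset[-R,R]$ containing $x$, and $\mathcal A\subset[-1/n,1)$, this yields
$$\E Z_2^\xi(B,\mathcal A)\le\exp\Big(n\sup_{\alpha\in\mathcal A}S(x,\alpha)+C_R\,n|B|+o(n)\Big).$$
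With \eqref{eq:S} and Lemma \ref{lem:one}(i), this bounds the second term in the lemma. The same estimate gives $\E Z_2^\xi(B,\mathcal A)\le e^{-cR^2n}$ for $B=\R\setminus[-R,R]$ and large $R$. It gives the bound $e^{-cn^2}$ if the second alternative in \eqref{eq:dich} holds on $B$.

Negative overlaps are handled as in \cite[Remark 4.1]{BS22}. The overlaps of all pairs from a finite set have a non-negative sum, so for $\alpha_0,\alpha_1\in(0,1)$,
\begin{equation}\label{eq:geom}
\alpha_0\,Z_2^\xi(B,[-1,-\alpha_0))\le\alpha_1\,Z_2^\xi(B,[0,\alpha_1])+Z_2^\xi(B,(\alpha_1,1))+Z(B).
\end{equation}
Taking $\alpha_0=1/n$ gives $Z(B)^2\le(n+1)\big(Z(B)+Z_2^\xi(B,[-1/n,1))\big)$. By \eqref{eq:dich} we can cover $D\setminus[\xs-\varepsilon,\xs+\varepsilon]$ by sets of the two negligible kinds just described and finitely many short intervals on which $|x|\ge|\xs|+\varepsilon$. On these intervals $\max(2\Sigma(x),\Sigma(x))\le2\Sigma(\xs)-c$, because $\Sigma(\xs)\ge0$. The triangle inequality in $L^2$ concludes the proof.
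\end{proof}

\section{Chaos bound for the determinant}\label{sec:chaos}

For a square integrable function $\psi$ of a GOE matrix $A$, let $\psi^{[k]}$ be its component in the $k$-th Wiener chaos. With $A'$ an independent copy of $A$, the noise operator is
$$P_r\psi(A)=\E\big[\psi(rA+\sqrt{1-r^2}A')\,\big|\,A\big]=\sum_kr^k\psi^{[k]}(A).$$
It preserves positivity. If $\pi$ is a polynomial of degree at most $k$, then
\begin{equation}\label{eq:dual}
|\E[\psi\pi]|\le r^{-k}\|P_r\psi\|_2\|\pi\|_2 .
\end{equation}
The number operator $\mathcal L$, which multiplies the $k$-th chaos by $k$, satisfies $\E[\psi\mathcal L\pi]=\frac2n\E\tr(\nabla\psi\nabla\pi)$. On polynomials of bounded degree all $L^p$ norms, $p<\infty$, are equivalent uniformly in $n$ by hypercontractivity. See \cite{Jan97} for these facts.

The next theorem says that after any fixed amount of noise, the $L^2$ norm of $f_K$ is controlled by its mean.

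\begin{theorem}[Chaos bound]\label{thm:chaos}
Fix $\xs\in\R$, $r\in(0,1)$ and $L,\eta>0$. There are $C,c>0$ such that for large $n$, all $K\subset\mathbb Z$, $m\in\{n,n-1,n-2\}$ and $|x-\xs|\le c$,
$$\|P_rf_K(x-A_m)\|_2\le Cn\int_{|y-\xs|\le\eta}e^{-Ln|x-y|}\,\E f_K(y-A_m)\,dy+e^{n(\Phi(\xs)-c)} .$$
\end{theorem}

\begin{rem}
We apply the theorem in the following form. Let $D^\circ=D\cap[\xs-\varepsilon_n,\xs+\varepsilon_n]$ with $\varepsilon_n\to0$. Since $\varphi(x)\le e^{Cn|x-y|}\varphi(y)$ near $\xs$, the theorem with $L$ large and Lemma \ref{lem:one}(i),(ii) give
\begin{equation}\label{eq:integrated}
\int_{D^\circ}\varphi(x)\,\|P_rf_{K_m}(x-A_m)\|_2\,dx\le CM .
\end{equation}
\end{rem}

By rescaling it suffices to treat $m=n$. Write $A=A_n$ and $f_x=f_K(x-A)$, viewed as a function of $A$. Let $\mathcal M$ be the Hilbert space of matrix valued functions $V$ with $V(OAO^T)=OV(A)O^T$ for all orthogonal $O$, normed by $\|V\|^2=\frac1n\E\tr(V^TV)$. Such a $V(A)$ is diagonal in the eigenbasis of $A$, hence symmetric. The map $\Pi V=\frac1n(\tr V)\mathrm{Id}$ is an orthogonal projection that preserves each chaos.

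The function $V_x=-\nabla f_x=f_x\,(x-A)^{-1}$ belongs to $\mathcal M$ and satisfies
\begin{equation}\label{eq:V}
(x-A)V_x=f_x\,\mathrm{Id},\qquad\Pi V_x=\frac{\partial_xf_x}n\,\mathrm{Id},\qquad\|V_x^{[k]}\|^2=\frac{k+1}2\|f_x^{[k+1]}\|_2^2 .
\end{equation}
We shall solve the first equation chaos by chaos. Put $\an_{ij}=\frac2n\nabla_{ij}$, whose adjoint is $\an_{ij}^*=A_{ij}-\an_{ij}$. Define mutually adjoint operators on $\mathcal M$ by $(\an V)_{ij}=\sum_l\an_{il}V_{lj}$ and $(\an^*V)_{ij}=\sum_l\an_{il}^*V_{lj}$. They lower and raise the order of the chaos by one, and $\an+\an^*$ is multiplication by $A$. The next lemma is a matrix form of the commutation relation for Dunkl operators \cite{Dun89}. It shows that $\an^*$ is almost an isometry on chaoses of order small compared to $n$.

\begin{lemma}\label{lem:comm}
There is an operator $\mathcal R$ that preserves the $k$-th chaos of $\mathcal M$ and has norm at most $2k/n$ on it, such that
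$$\an\an^*=1+\frac1n+\mathcal R,\qquad\an^*\an=1-\Pi+\mathcal R .$$
\end{lemma}

\begin{proof}
Put $(\mathcal RV)_{ij}=\sum_{l,q}\an_{ql}^*\an_{li}V_{qj}$. The first identity follows from $\sum_l[\an_{il},\an_{lq}^*]=\frac{n+1}n\one_{\{i=q\}}$, and it shows that $\mathcal R$ is self-adjoint. For $V$ in the $k$-th chaos, Cauchy--Schwarz gives
$$|\langle V,\mathcal RV\rangle|=\frac1n\Big|\sum_{i,j,l,q}\E[(\an_{ql}V_{ij})(\an_{li}V_{qj})]\Big|\le\frac1n\sum_{i,j,l,q}\E[(\an_{ql}V_{ij})^2]=\frac{2k}n\|V\|^2 .$$
Since the $\an_{ij}$ commute,
$$(\an^*\an V-\mathcal RV)_{ij}=\frac1n\sum_q2\big((A\nabla)_{iq}-(A\nabla)_{qi}\big)V_{qj}.$$
The operator $2((A\nabla)_{iq}-(A\nabla)_{qi})$ differentiates in the direction $[\Omega,A]$, where $\Omega=E_{qi}-E_{iq}$ in terms of matrix units. By equivariance it maps $V$ to $[\Omega,V]$. Now
$$[\Omega,V]_{qj}=V_{ij}-\one_{\{i=q\}}V_{qj}-\one_{\{i=j\}}V_{qq}+\one_{\{q=j\}}V_{qi},$$
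and the sum of this over $q$ is $nV_{ij}-\one_{\{i=j\}}\tr V$. This is the second identity.
\end{proof}

\begin{lemma}\label{lem:grad}
Let $\eta>0$ be small enough in terms of $\xs$ and $r$, and put $\Xi=e^{n(\Phi(\xs)-\eta)}$. For $|x-\xs|\le\eta$ and $s\in[0,r]$,
$$\|P_sV_x\|\le C\sum_{j=-1}^1\|P_sf_{x+j/n}\|_2+\Xi .$$
\end{lemma}

\begin{proof}
As $\Phi$ is $1$-Lipschitz, (G1) bounds the $L^4$ norms of $f_x$ and $\|V_x\|_{\mathrm{op}}$ by $e^{3\eta n}\Xi$.

Suppose first that $|\xs|>2$. On the event $\|A\|_{\mathrm{op}}\le1+|\xs|/2$ we have $\|V_x\|_{\mathrm{op}}\le Cf_x$. By positivity of $P_s$ this event contributes at most $C\|P_sf_x\|_2$. Its complement contributes at most $e^{-cn}e^{3\eta n}\Xi\le\Xi$ by (G2).

Now let $|\xs|\le2$. Take a small $\varepsilon>0$ and $\eta\le\varepsilon$, and drop the index $x$. The $k$-th chaos of the first equation in \eqref{eq:V} is
$$xV^{[k]}-\an V^{[k+1]}-\an^*V^{[k-1]}=f^{[k]}\,\mathrm{Id},$$
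where components of negative order are zero. Applying $\an^*$ and Lemma \ref{lem:comm} gives
$$V^{[k+1]}-x\an^*V^{[k]}+(\an^*)^2V^{[k-1]}=(\Pi-\mathcal R)V^{[k+1]}-\an^*(f^{[k]}\,\mathrm{Id}).$$
This holds for $k=-1$ too, because $V^{[0]}$ is a multiple of the identity.

Let $W=\sum_{k\le\varepsilon n}s^kV^{[k]}$, and let $T$ be $s\an^*$ followed by the projection onto the chaoses of order at most $\varepsilon n$. Multiplying the last display by $s^{k+1}$ and summing gives
$$(1-xT+T^2)W=(\Pi-\mathcal R)W-T(P_sf\,\mathrm{Id}).$$
By Lemma \ref{lem:comm}, $\|T\|\le r(1+2\varepsilon)$ and $\|\mathcal RW\|\le2\varepsilon\|W\|$. Since $|x|\le2+\varepsilon$, we can factor $1-xT+T^2=(1-zT)(1-z^{-1}T)$ with $z\in\mathbb C$ and $|z^{\pm1}|\le1+2\sqrt\varepsilon$. For $\varepsilon$ small in terms of $r$, the inverse of this operator has norm at most $4(1-r)^{-2}$, and the term $\mathcal RW$ can be absorbed. Therefore
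$$\|W\|\le C\big(\|\Pi W\|+\|P_sf\|_2\big)\le C\big(n^{-1}\|\partial_xP_sf_x\|_2+\|P_sf_x\|_2\big).$$
Moreover $\|P_sV-W\|\le r^{\varepsilon n}e^{3\eta n}\Xi\le\Xi$ for small $\eta$.

It remains to bound the derivative in $x$. The variable $\frac1n\tr A'$ is $N(0,2/n^2)$ and independent of the traceless part of $A'$. Thus $x\mapsto P_sf_x(A)$ is the convolution of a non-negative function with a centered Gaussian density $\phi$ of variance $2(1-s^2)/n^2$. Such a density satisfies
\begin{equation}\label{eq:conv}
|\phi'(y)|\le Cn\big(\phi(y+\tfrac1n)+\phi(y-\tfrac1n)\big),\qquad\phi(y)\le Cn\int_{|y'-y|\le1/n}\phi(y')\,dy' .
\end{equation}
Hence $n^{-1}|\partial_xP_sf_x|\le C(P_sf_{x+1/n}+P_sf_{x-1/n})$ pointwise.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:chaos}]
We may decrease $\eta$ and assume $L\ge6$. For $|x-\xs|\le\eta/4$ and $t\in[0,r^2]$ put
$$\mathcal E(t)=\sum_{|j|\le\eta n/2}e^{-2L|j|}\,\|P_{\sqrt t}f_{x+j/n}\|_2^2 .$$
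By \eqref{eq:V}, $\frac d{dt}\|P_{\sqrt t}f_y\|_2^2=2\|P_{\sqrt t}V_y\|^2$. Apply Lemma \ref{lem:grad} to each term. The two neighbours that fall outside the range of summation contribute at most $Ce^{-L\eta n}e^{6\eta n}\Xi^2\le C\Xi^2$. Hence $\mathcal E'\le C(\mathcal E+\Xi^2)$, and so $\mathcal E(r^2)\le C(\mathcal E(0)+\Xi^2)$. Since $P_0$ is the expectation,
$$\|P_rf_x\|_2\le C\sum_{|j|\le\eta n/2}e^{-L|j|}\,\E f_{x+j/n}+C\Xi .$$
The second inequality in \eqref{eq:conv}, with $s=0$, bounds the sum by the required integral.
\end{proof}

\section{Reduction to the 2-spin couplings}\label{sec:reduction}

Write the $2$-spin part of $h$ as $\frac{\sqrt\theta}2\sigma^TJ\sigma$, where $J$ has the law of $A_{n+1}$ and is independent of the rest of $h$. From now on we assume $\E Z\to\infty$.

\begin{theorem}[Only the $2$-spin part fluctuates]\label{thm:reduction}
We have $\|Z\|_2\le C\,\E Z$ and $\|Z-\E[Z|J]\|_2=o(\E Z)$.
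\end{theorem}

By Lemma \ref{lem:negl} we can fix $\varepsilon_n\to0$ so slowly that $D^\circ=D\cap[\xs-\varepsilon_n,\xs+\varepsilon_n]$ satisfies $\|Z-Z(D^\circ)\|_2=o(\E Z)$. Fix $r\in(\sqrt\theta,1)$. Regard $F_{x,e,y,b}=F(x-A,e,y,b)$ and $\bar F$ as functions of $A=A_{n-1}$, and put
$$\Theta(x)=\|P_r\bar F\|_2+M/\varphi(x),$$
which does not depend on $e$. By \eqref{eq:integrated} and Lemma \ref{lem:one}(i),
\begin{equation}\label{eq:Theta}
\int_{D^\circ}\varphi\Theta\,dx\le CM,\qquad\inf_{D^\circ}\Theta\ge e^{n\Phi(\xs)-o(n)} .
\end{equation}
By \eqref{eq:lip} and positivity of $P_r$,
\begin{equation}\label{eq:Fk}
\big\|F^{[k]}_{x,e,y,b}-F^{[k]}_{x,e,\tilde y,\tilde b}\big\|_2\le r^{-k}(|y-\tilde y|+|b-\tilde b|)\,\Theta(x),\qquad F_{x,e,0,0}=0 .
\end{equation}
When $a_3>0$, the directions $e_1,e_2$ in \eqref{eq:KR2} are correlated even at $\alpha=0$. The following lemma shows that this does not matter.

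\begin{lemma}\label{lem:angle}
Let $\hat F_x$ be the average of $F_{x,e,y_*,b_*}$ over the unit vector $e$. For fixed $k$, all $x\in D^\circ$ and all $e$,
$$\big\|F^{[k]}_{x,e,y_*,b_*}-\hat F_x^{[k]}\big\|_2\le C_kn^{-1/2}\Theta(x).$$
\end{lemma}

\begin{proof}
Extend $F$ to $e\in\R^{n-1}$ by \eqref{eq:schur}, and let $\Gamma$ be its gradient in $e$. Then $\Gamma=\beta(x-A)^{-1}e$ with a scalar $\beta$ that satisfies $|\beta|+|\beta\gamma|\le C\bar F$. By invariance the norm in the lemma does not depend on $e$. So by the Poincar\'e inequality on the sphere it suffices to prove $\|\Gamma^{[k]}\|_2\le C_k\Theta$, with the Euclidean norm on vectors.

Fix $e$. The map $A\mapsto\Gamma^{[k]}$ is a polynomial of degree at most $k$, equivariant under the orthogonal maps that fix $e$. Let $A''$ be the compression of $A$ to $e^\perp$ and $z$ the projection of $Ae$ to $e^\perp$. By the first fundamental theorem of invariant theory \cite{Pro76}, $\Gamma^{[k]}$ lies in the span of $e$ and $(A'')^jz$, $j<k$. This is the span of $e,Ae,\dots,A^ke$. Hence $\Gamma^{[k]}=\pi(A)e$ for a random polynomial $\pi$ of degree at most $k$.

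Outside an event of probability $e^{-cn}$, the Gram matrix of $e,Ae,\dots,A^ke$ is close to the moment matrix of $\semi$, by Gaussian concentration. The latter matrix is invertible, so the coefficients of $\pi$ are then $O(|\Gamma^{[k]}|)$. Writing $\pi(\lambda)=\pi(x)+(x-\lambda)\tilde\pi(\lambda)$, we obtain
$$|\Gamma\cdot\Gamma^{[k]}|=\big|\beta\gamma\,\pi(x)+\beta\,e^T\tilde\pi(A)e\big|\le C\bar F\,|\Gamma^{[k]}| .$$
The restriction of $\Gamma$ to the exceptional event has $L^2$ norm at most $e^{n(\Phi(\xs)-c)}\le\Theta$, by (G1) and \eqref{eq:Theta}. Finally, \eqref{eq:dual} and hypercontractivity give
$$\E\big[\bar F|\Gamma^{[k]}|\big]^2\le\E[\bar F]\;\E\big[\bar F|\Gamma^{[k]}|^2\big]\le C\Theta^2\|\Gamma^{[k]}\|_2^2 .$$
Thus $\|\Gamma^{[k]}\|_2^2=\E[\Gamma\cdot\Gamma^{[k]}]\le C\Theta\|\Gamma^{[k]}\|_2$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:reduction}]
For both choices of $\zeta$ we have $v_\pm(\alpha)=v+O(\alpha^2)$ and
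$$\frac12\ln g(\alpha)-\xs^2\Big(\frac1v-\frac1{v_+(\alpha)}\Big)=\frac\tau2\alpha^2+O(|\alpha|^3).$$
The constant $\tau$ is the same for both, as it depends on $\zeta$ only through $\zeta''(0)=\theta$. By \eqref{eq:BS}, $\tau\ge(1-\xs^2/\bar x^2)(1-\rho^2)>0$.

Fix a small $\alpha_0>0$. Inserting the density of $(X_1,X_2)$ in \eqref{eq:KR2}, we get for $\mathcal A\subset[-\alpha_0,\alpha_0]$
$$\E Z_2^\zeta(D^\circ,\mathcal A)=\cn^2\int_{\mathcal A}\int_{D^\circ}\int_{D^\circ}\mathcal K^\zeta\,\Delta^\zeta\,\varphi(x_1)\varphi(x_2)\,dx_1dx_2\,d\alpha .$$
Here $\Delta^\zeta$ is the conditional expectation of the product of the two factors $F$ given $X_i=x_i$. Since $|S_{n-1}|/|S_n|\sim\sqrt{n/2\pi}$, uniformly in $x_1,x_2\in D^\circ$,
$$\mathcal K^\zeta=\big(1+O(\alpha)+o(1)\big)\sqrt{\frac n{2\pi(1-\rho^2)}}\exp\Big(-\frac{n\alpha^2}2\big(\tau+O(\alpha)+o(1)\big)\Big).$$
Integrating out the matrices first gives
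$$\Delta^\zeta=\E_\alpha\Big[\sum_k\zeta''(\alpha)^k\big\langle F^{[k]}_{x_1,e_1,y_1,b_1},F^{[k]}_{x_2,e_2,y_2,b_2}\big\rangle\,\Big|\,X_1=x_1,X_2=x_2\Big].$$
For small $\alpha_0$ we have $|\zeta''(\alpha)|/r^2\le1-c$. By \eqref{eq:Fk} and Lemma \ref{lem:two}(ii), the $k$-th term then contributes at most $C(1-c)^k\Theta(x_1)\Theta(x_2)$. With \eqref{eq:Theta} we obtain
\begin{equation}\label{eq:gausstail}
\E Z_2^\zeta(D^\circ,\mathcal A)\le C\,\E[Z]^2\int_{\mathcal A}\sqrt n\,e^{-n\tau\alpha^2/4}d\alpha .
\end{equation}

Now let $\alpha\in\mathcal A_R=[-R/\sqrt n,R/\sqrt n]$ for fixed $R$. Applying \eqref{eq:Fk} and Lemmata \ref{lem:two}(ii) and \ref{lem:angle} term by term, we find that uniformly
$$\Delta^\zeta=\sum_k\theta^k\big\langle\hat F_{x_1}^{[k]},\hat F_{x_2}^{[k]}\big\rangle+o\big(\Theta(x_1)\Theta(x_2)\big).$$
The main terms of $\mathcal K^\zeta$ and $\Delta^\zeta$ do not depend on $\zeta$. For $\zeta(t)=\theta t^2/2$ the expected number of all pairs is $\E[\E[Z|J]^2]$. Hence
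\begin{equation}\label{eq:same}
\E Z_2^\xi(D^\circ,\mathcal A_R)\le\E\big[\E[Z|J]^2\big]+o(\E[Z]^2).
\end{equation}

It remains to account for the other overlaps in $\E[Z(D^\circ)^2]$. The diagonal contributes at most $\E Z=o(\E[Z]^2)$. Overlaps in $[\alpha_1,1)$ contribute $o(\E[Z]^2)$ for every $\alpha_1>0$, by Lemma \ref{lem:negl}. By \eqref{eq:geom} and \eqref{eq:gausstail}, overlaps below $-\alpha_0$ contribute at most $(C\alpha_1/\alpha_0+o(1))\E[Z]^2$. This is $o(\E[Z]^2)$ because $\alpha_1$ is arbitrary. Thus \eqref{eq:gausstail} gives $\|Z\|_2\le C\,\E Z$. Using \eqref{eq:gausstail} on $[-\alpha_0,\alpha_0]\setminus\mathcal A_R$ and letting $R\to\infty$ in \eqref{eq:same}, we get $\E[Z^2]\le\E[\E[Z|J]^2]+o(\E[Z]^2)$. This is the second claim.
\end{proof}

\section{Proof of the main results}\label{sec:main}

If $a_2=0$, then $Z$ is independent of $J$ and $\delta_k=0$ for all $k\ge1$, so Theorem \ref{thm:reduction} already gives the limits in Theorem \ref{thm:main}. We therefore assume $\theta>0$ and study
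$$\Lambda=\E[Z|J]/\E Z .$$
This is a conjugation invariant probability density with respect to the law of $J$.

Let $T_k,U_k$ be the Chebyshev polynomials with $T_k(2\cos\vartheta)=2\cos k\vartheta$ and $U_k(2\cos\vartheta)=\sin((k+1)\vartheta)/\sin\vartheta$. Then $T_k'=kU_{k-1}$, and the $U_k$, $k\ge0$, are orthonormal for $\semi$. For a symmetric matrix $Y$ put
$$t_k(Y)=\tr T_k(Y)-\E\tr T_k(A_n),\qquad t=(t_1,t_2,\dots).$$
By \cite{Joh98}, $t(A_n)$ converges to a sequence $\mathcal T$ of independent $N(0,2k)$ variables. Convergence of sequences always refers to finite dimensional distributions. By hypercontractivity all moments converge as well.

\begin{lemma}[Traces under the size biased law]\label{lem:shift}
Under $\P$ the sequence $t(J)$ converges to $\mathcal T$. Under $\Lambda\,d\P$ it converges to $(\mathcal T_k+\delta_k)_{k\ge1}$.
\end{lemma}

We use the commuting operators $\bn_k=t_k-2k\,\partial/\partial t_k$ on polynomials in $t$. For a partition $\nu=(\nu_1,\dots,\nu_j)$ let $\mathsf H_\nu=\bn_{\nu_1}\cdots\bn_{\nu_j}1$. These are the Hermite polynomials, orthogonal for the law of $\mathcal T$. They satisfy $\E\mathsf H_\nu(\mathcal T+s)=\prod_is_{\nu_i}$ for any deterministic sequence $s$.

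\begin{proof}[\bf Proof of Lemma \ref{lem:shift}]
\emph{Step 1: $\mathsf H_\nu(t(A_n))$ is within $o(1)$ in $L^2$ of the chaos of order $|\nu|=\sum_i\nu_i$.} This function $\psi$ is a polynomial of degree at most $|\nu|$. We have $\nabla t_k=kU_{k-1}(A_n)$ and $\frac1n\tr(U_{k-1}U_{l-1})(A_n)\to\one_{\{k=l\}}$. Therefore
$$\E[\psi\mathcal L\psi]\to\sum_k2k^2\,\E[(\partial_k\mathsf H_\nu)(\mathcal T)^2]=|\nu|\,\E[\mathsf H_\nu(\mathcal T)^2]=|\nu|\lim\E[\psi^2].$$
This forces the components of lower order to vanish in the limit.

\smallskip\noindent\emph{Step 2: the Hessian at a counted point.} Let $\Q$ be the law of $(X,A)$ reweighted by $\one_D(X)f_K(X-A)/M$. Let $\Q^\circ$ be $\Q$ conditioned on $X\in D^\circ$, an event of probability $1-o(1)$. A Gaussian change of measure and Lemma \ref{lem:one}(iii) give
$$\E_\Q e^{s\tr A}=\frac{e^{s^2}}M\int_D\varphi(x)u_n(x-2s/n)\,dx\to e^{s^2-2\mu s}.$$
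So $t_1(A)$ converges to $N(-2\mu,2)$ under $\Q$, and hence under $\Q^\circ$. By \eqref{eq:dual} and \eqref{eq:integrated},
\begin{equation}\label{eq:transfer}
|\E_{\Q^\circ}\pi_X(A)|\le C_k\sup_{x\in D^\circ}\|\pi_x\|_2\quad\text{for polynomials $\pi_x$ of degree at most }k.
\end{equation}
The moments of $t_1(A)$ under $\Q^\circ$ therefore converge, that is, $\E_{\Q^\circ}[\bn_1^j1]\to(-2\mu)^j$.

Let $\psi$ be a fixed polynomial in $t(A)$, and let $f_x,V_x$ be as in Section \ref{sec:chaos}. Then
$$\frac1k\E[f_x\psi\,\mathcal Lt_k]=\frac2n\E\big[f_x\tr(\nabla\psi\,U_{k-1}(A))\big]-\frac2n\E\big[\psi\tr(V_xU_{k-1}(A))\big].$$
By \eqref{eq:V}, $V_xU_{k-1}(A)=U_{k-1}(x)V_x-f_x\tilde U(A)$, where $\tilde U(\lambda)=\frac{U_{k-1}(x)-U_{k-1}(\lambda)}{x-\lambda}$. The three term recurrence gives $\int\tilde U\,d\semi=U_{k-2}(x)$. Replace $\mathcal Lt_k$ by $kt_k$, using Step 1, and normalized traces of polynomials by their limits. This gives
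$$\E[f_x\,\bn_k\psi]=-\frac2nU_{k-1}(x)\,\E[\psi\tr V_x]+2U_{k-2}(x)\,\E[f_x\psi]+\E[f_x\pi_x],$$
where $\pi_x$ has bounded degree and $\|\pi_x\|_2\to0$ uniformly on $D^\circ$. We eliminate $\E[\psi\tr V_x]$ by means of the case $k=1$, in which $U_0=1$ and $U_{-1}=0$. Integrating over $x$ and using \eqref{eq:transfer}, we find
$$\E_{\Q^\circ}[\bn_k\psi]=U_{k-1}(\xs)\,\E_{\Q^\circ}[\bn_1\psi]+2U_{k-2}(\xs)\,\E_{\Q^\circ}[\psi]+o(1).$$
Note that $q_k=\mu U_{k-1}(\xs)-U_{k-2}(\xs)$. Induction on the number of parts of $\nu$ that exceed $1$ now yields
\begin{equation}\label{eq:herm}
\E_{\Q^\circ}\mathsf H_\nu(t(A))\to\prod_i(-2q_{\nu_i}).
\end{equation}

\smallskip\noindent\emph{Step 3: from the Hessian to $J$.} Let $\sigma$ be the last basis vector of $\R^N$. For bounded invariant $\psi$ the Kac-Rice formula gives
\begin{equation}\label{eq:palm}
\E[\Lambda\psi(J)]=M^{-1}\,\E\big[\psi(J)\one_D(X)f_K(X-A)\,\big|\,\nabla_{\mathrm{sp}}h(\sigma)=0\big].
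\end{equation}
Write $J=\left(\begin{smallmatrix}J'&z\\ z^T&J_{NN}\end{smallmatrix}\right)$. Under the law on the right, $(X,A)$ has law $\Q$, and Gaussian regression shows that
$$J'=\sqrt\theta A+\sqrt{1-\theta}A',\qquad z\sim N\Big(0,\frac{1-\rho}n\mathrm{Id}\Big),\qquad J_{NN}=\frac{2\sqrt\theta}vX+O_\P(n^{-1/2}).$$
Here $A'$ is a copy of $A_n$, and $A'$, $z$ and $(X,A)$ are independent. We may replace $\Q$ by $\Q^\circ$. Averaging over $A'$ amounts to applying $P_{\sqrt\theta}$. So by Step 1, \eqref{eq:transfer} and \eqref{eq:herm}, the mean of $\mathsf H_\nu(t(J'))$ tends to $\theta^{|\nu|/2}\prod_i(-2q_{\nu_i})$. By the method of moments, $t(J')$ converges to $(\mathcal T_k-2\theta^{k/2}q_k)_k$.

In particular the spectral moments of $J'$ tend to those of $\semi$, so $z^TU_k(J')z\to(1-\rho)\one_{\{k=0\}}$ in probability. As formal power series in $w$, one has $-\ln(1-w\lambda+w^2)=\sum_{k\ge1}T_k(\lambda)w^k/k$ and $(1-w\lambda+w^2)^{-1}=\sum_{k\ge0}U_k(\lambda)w^k$. The Schur complement formula gives, coefficient by coefficient in probability,
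$$\frac{\det(1-wJ+w^2)}{\det(1-wJ'+w^2)}=1-wJ_{NN}+w^2-w^2z^T(1-wJ'+w^2)^{-1}z\to1-p_1w+\rho w^2 .$$
Since $-\ln(1-p_1w+\rho w^2)=\sum_{k\ge1}p_kw^k/k$, we conclude that $t_k(J)-t_k(J')\to p_k$. This proves the second claim. Under $\P$ the same ratio tends to $1$, which proves the first.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:main}]
We first show that the chaos expansion of $\Lambda$ has uniformly small tails. Pick $p\ge3$ with $a_p>0$ and consider the mixture
$$\tilde\xi(t)=\xi(t)-a_pt^p+\frac{pa_p}2\Big(\frac{t^2}2+\frac{t^{2p-2}}{2p-2}\Big).$$
It has the same first two derivatives at $1$ as $\xi$, and $\tilde\theta=\tilde\xi''(0)>\theta$. Let $\tilde\Lambda$ be the corresponding density. The law of $(X,\nabla_{\mathrm{sp}}h,A)$ is the same for both mixtures, and its covariance with $J$ is proportional to $\sqrt\theta$. Hence \eqref{eq:palm} gives $\E[\Lambda\psi]=\E[\tilde\Lambda P_r\psi]$ with $r=(\theta/\tilde\theta)^{1/2}<1$. In other words $\Lambda=P_r\tilde\Lambda$. Theorem \ref{thm:reduction} for $\tilde\xi$ shows that $\|\tilde\Lambda\|_2\le C$. Therefore $\Lambda_{\le k}=\sum_{j\le k}\Lambda^{[j]}$ satisfies
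\begin{equation}\label{eq:tail}
\|\Lambda-\Lambda_{\le k}\|_2\le Cr^k\qquad\text{uniformly in }N.
\end{equation}

The function $\Lambda_{\le k}$ is an invariant polynomial of degree at most $k$. It is therefore the orthogonal projection of $\Lambda$ onto the span of the $\mathsf H_\nu(t(J))$ with $|\nu|\le k$. By Lemma \ref{lem:shift} and hypercontractivity, the Gram matrix of these functions converges to that of the $\mathsf H_\nu(\mathcal T)$. Also $\E[\Lambda\mathsf H_\nu(t(J))]\to\prod_i\delta_{\nu_i}$, where uniform integrability follows from $\|\Lambda\|_2\le C$. Hence, in distribution and with convergence of second moments,
$$\Lambda_{\le k}\to\sum_{|\nu|\le k}\frac{\prod_i\delta_{\nu_i}}{\E[\mathsf H_\nu(\mathcal T)^2]}\,\mathsf H_\nu(\mathcal T).$$
As $k\to\infty$ the second moment of the right side increases to $e^{\varsigma^2}$. It is bounded, so $\varsigma<\infty$. The right side is then the truncated Hermite expansion of
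$$\exp\Big(\sum_{j\ge1}\frac{\delta_j\mathcal T_j}{2j}-\frac{\varsigma^2}2\Big),$$
which has the law of $e^{\varsigma G-\varsigma^2/2}$. Together with \eqref{eq:tail} and Theorem \ref{thm:reduction}, this proves both limits. By Lemma \ref{lem:negl}, an upper endpoint $\ell'>\xs$ changes $Z$ by $o(\E Z)$ in $L^2$.

Finally we check that $\varsigma>0$ when $\theta>0$. Suppose that $\delta_1=2\sqrt\theta(\xs/v-\mu)$ vanishes. Since $\Phi'(x)\le x/2<x/v$ for $x>0$, we must have $|\xs|\le2$. As $\kappa v^2>4$, it follows that
$$\delta_2=2\theta(\kappa-1)\Big(\frac{\xs^2}{\kappa v^2}-1\Big)\ne0 .\qedhere$$
\end{proof}

\begin{proof}[\bf Proof of Corollaries \ref{cor:conj} and \ref{cor:pure}]
For $x\in[2,r_0]$ apply case (a) with $\ell_N=x-\varepsilon$ and $\ell'=x+\varepsilon$. Then $\xs=\max(2,x-\varepsilon)<r_0$. The limit law has no atom at zero, so $\frac1N\ln\Num([x-\varepsilon,x+\varepsilon])\to I(\xs)$ in probability by Lemma \ref{lem:one}(i). Letting $\varepsilon\searrow0$ gives Corollary \ref{cor:conj}. For the excluded mixture $\xi(t)=t^2/2$ the statement is immediate: $r_0=r_\infty=2$, and there are exactly two local maxima, whose radial derivative tends to $2$.

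Corollary \ref{cor:pure} follows from cases (b) and (c) with $a_2=0$. In case (c) one argues along subsequences on which $k_N/N$ converges.
\end{proof}

\end{document}
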